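\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\FF}{\mathcal F}
\newcommand{\TT}{\mathcal T}
\newcommand{\dd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The outradius of Hastings--Levitov clusters]
{Tightness and convergence of the recentered outradius of Hastings--Levitov clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Hastings--Levitov cluster HL(0) built from $n\ge\tau/c$ particles of small capacity $c$. We prove that the logarithm of its outradius equals
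$cn+\sqrt{c/2}\,\big(\log\frac1c-\frac32\log\log\frac1c\big)+O(\sqrt c)$,
whatever the shape of the particles, and that the error term, divided by $\sqrt c$, converges in law to a randomly shifted Gumbel variable. This answers a question of Silvestri. The main step is a comparison of Sudakov--Fernique type, with an error of order $1$, between the growth process and a logarithmically correlated Gaussian field.
\end{abstract}

\maketitle

\section{Introduction}

We study the Hastings--Levitov growth model HL(0) of \cite{HL} in the limit of small particles. Let $\Delta=\{z\in\mathbb C:|z|>1\}$. A particle of capacity $c>0$ is described by an injective holomorphic map $F:\Delta\to\Delta$ with $F(z)=e^cz+O(1)$ at infinity. By the Schwarz lemma, $\log (F(z)/z)$ has positive real part, and hence
\begin{equation}\label{eq-herglotz}
\log\frac{F(z)}{z}=c\int\frac{z+e^{-i\sqrt c\,u}}{z-e^{-i\sqrt c\,u}}\,\nu(du)
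\end{equation}
for a probability measure $\nu$. We assume throughout that $\nu$ is supported in $[-\Lambda,\Lambda]$, with $\Lambda$ fixed. The standard example is the slit, for which $(F+1)^2/F=e^c(z+1)^2/z$. In that case one can take $\Lambda=2$, and $\nu$ converges to the semicircle law as $c\to0$.

Let $\Theta_1,\Theta_2,\ldots$ be independent uniform angles, and set
$$F_k(z)=e^{i\Theta_k}F(e^{-i\Theta_k}z),\qquad \Phi_n=F_1\circ\cdots\circ F_n .$$
The cluster is the compact set $\mathbb C\setminus\Phi_n(\Delta)$, which has capacity $e^{cn}$. Its outradius $R_n$ is the largest modulus of its points. Define
$$M_n=\frac{\log R_n-cn}{\sqrt c},\qquad
m_c=\frac1{\sqrt2}\Big(\log\frac1c-\frac32\log\log\frac1c\Big).$$
Our aim is the following limit law.

\begin{theorem}\label{theo-1}
Let $c\to0$ along a sequence for which $\nu$ converges weakly to some $\nu_0$ and $cn\to T\in(0,\infty]$. Then there is a constant $b=b(\nu_0,T)\in(0,\infty)$ such that, for all $x\in\R$,
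$$P(M_n-m_c\le x)\longrightarrow E\exp\big(-b\,\ZZ_Te^{-\sqrt2x}\big).$$
Here $\ZZ_T$ is a positive and finite random variable whose law depends only on $T$.
\end{theorem}

Thus the shape of the particle affects the limit only through a translation. The variable $\ZZ_T$, defined in Section \ref{sec-gauss}, is the limit of the derivative martingale of the Gaussian field on the circle with covariance $\log|(1-e^{-2T+i\theta})/(1-e^{i\theta})|$.

Norris and Turner \cite{NT} proved that the cluster is close to a disc of radius $e^{cn}$, with a relative error $c^{1/3}$ up to logarithms. The estimates of Norris, Silvestri and Turner \cite{NST} bring the exponent arbitrarily close to $1/2$. Silvestri \cite{Si} showed that the fluctuations of $\Phi_n$ converge to a Gaussian field with logarithmically correlated boundary values. In \cite[Section 7]{Si} she asked for the asymptotic behavior of the maxima of the cluster boundary. The closest result that we know of is due to Berger and Procaccia \cite{BP}. It concerns the stationary version of the model on the line \cite{BPT}, and gives an upper bound of logarithmic order for the maximal fluctuation of the height. As far as we are aware, even the leading order of $M_n$ had not been determined.

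Theorem \ref{theo-1} rests on the next result, which requires no convergence of $\nu$ or $cn$.

\begin{theorem}\label{theo-2}
For all $\Lambda,\tau>0$ there exist $c_0,C>0$ such that
$$E|M_n-m_c|\le C\qquad\text{whenever $c\le c_0$ and $cn\ge\tau$.}$$
In particular, the variables $M_n-EM_n$ are tight in this range, and
$$E\log R_n=cn+\sqrt{\frac c2}\Big(\log\frac1c-\frac32\log\log\frac1c\Big)+O(\sqrt c).$$
\end{theorem}

These asymptotics are those of a branching random walk. Our strategy is that of Bramson and Zeitouni \cite{BZ} for the planar Gaussian free field. They evaluate a maximum up to $O(1)$ by using the Sudakov--Fernique inequality to pass to a branching random walk and to a stationary modification of it. Ding, Roy and Zeitouni \cite{DRZ} extended this to general logarithmically correlated Gaussian fields.

The field that we need to compare is not Gaussian, and the proof has two parts. In the first, we compose the maps $F_k$ in reverse order, which produces a martingale that runs from fine to coarse scales. We then replace its increments by Gaussian ones in a smoothed maximum. This technique comes from the proof of the Sudakov--Fernique inequality in \cite{Ch} and from Lindeberg's method for spin glasses \cite{CH}. The errors have to be estimated at the points that carry the maximum, which are far from typical. Nevertheless, because the coarse scales are independent of the fine ones, Jensen's inequality shows that the errors are summable over all scales. In the second part, needed only for Theorem \ref{theo-1}, we absorb the finest, non-Gaussian, scales into the variance of the Gaussian field, and apply a theorem of Schweiger and Zeitouni \cite{SZ}.

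We do not treat short times $cn\to0$, the stationary model, or the models HL($\alpha$) with $\alpha>0$.

Section \ref{sec-prelim} introduces smoothed maxima, the reversed flow and the Gaussian field. The comparison is proved in Section \ref{sec-comp}, and Theorem \ref{theo-2} is deduced from it in Section \ref{sec-tight}. Section \ref{sec-limit} reduces Theorem \ref{theo-1} to a statement about perturbed Gaussian fields, which is proved in Section \ref{sec-gauss}. The appendix contains the proofs of two estimates on single trajectories of the flow.

\medskip\noindent
{\bf Notation:} constants $C$ may vary from one occurrence to the next. They may depend on $\Lambda$ and on parameters that are held fixed, such as $\tau,q,\beta$, but never on $c$, $n$ or $N$. All estimates are stated for $c$ small enough, depending on the same parameters. We write $x^*$ for the largest coordinate of a vector $x$, and $\|\cdot\|_2$ for the $L^2(P)$ norm.

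\section{Preliminaries and approximations}\label{sec-prelim}

\subsection{Smoothed maxima}
For a finite set $I$, vectors $x,\phi\in\R^I$ and $\beta\ge1$, let
$$S_\beta(x)=\frac1\beta\log\sum_{a\in I}e^{\beta x_a},\qquad
p_a(x)=e^{\beta(x_a-S_\beta(x))},\qquad
\langle\phi\rangle_x=\sum_{a\in I}p_a(x)\phi_a .$$
For $\beta\ge6$ we have $S_\beta(x)-x^*\le(6/\beta)(S_6(x)-x^*)$. Also, $2S_{12}(x)\le x^*+S_6(x)$. Therefore,
\begin{equation}\label{eq-soft}
0\le S_\beta(x)-x^*\le\frac{12}\beta\big(S_6(x)-S_{12}(x)\big),\qquad\beta\ge6 .
\end{equation}

Let $\TT$ be the set of $\psi\in C^3(\R)$ with $|\psi'|,|\psi''|,|\psi'''|\le1$. For integrable real random variables, set
$$\dd(X,X')=\sup_{\psi\in\TT}|E\psi(X)-E\psi(X')|\le E|X-X'| .$$
If $\psi\in\TT$ and $\Psi=\psi\circ S_\beta$, then differentiation gives
\begin{equation}\label{eq-deriv}
\begin{gathered}
|\partial_a\partial_{a'}\Psi(x)|\le C\big(p_a(x){\bf 1}_{a=a'}+p_a(x)p_{a'}(x)\big),\\
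\Big|\frac{d^3}{dt^3}\Psi(x+t\xi)\Big|\le C\langle|\xi|^3\rangle_{x+t\xi},
\end{gathered}
\end{equation}
where $C$ depends only on $\beta$.

\begin{lemma}\label{lem-gibbs}
The following hold for random vectors in $\R^I$.

{\rm(a)} If $\phi\ge0$ and $(Y,\phi)$ is independent of $X$, then
$$E\langle\phi\rangle_{X+Y}\le\Big(\sum_aEp_a(X)\,\|\phi_a\|_2\Big)\max_a\big(Ee^{4\beta|Y_a|}\big)^{1/2}.$$

{\rm(b)} If $(Y,Y')$ is independent of $X$ and $Ep_a(X)=1/|I|$ for all $a$, then
$$E|S_\beta(X+Y)-S_\beta(X+Y')|\le\frac1{|I|}\sum_a\|Y_a-Y_a'\|_2\;\max_a\big(Ee^{4\beta(|Y_a|\vee|Y'_a|)}\big)^{1/2}.$$

{\rm(c)} If $G,G'$ are centered Gaussian and independent of the integrable vector $Y$, then
$$\dd\big(S_\beta(Y+G),S_\beta(Y+G')\big)\le C\max_{a,a'}|EG_aG_{a'}-EG'_aG'_{a'}| .$$
\end{lemma}

\begin{proof}
By Jensen's inequality,
$$\langle\phi\rangle_{X+Y}=\frac{\langle\phi e^{\beta Y}\rangle_X}{\langle e^{\beta Y}\rangle_X}
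\le\sum_{a,a'}p_a(X)p_{a'}(X)\,\phi_ae^{\beta(Y_a-Y_{a'})}.$$
Part (a) follows from independence and H\"older's inequality. Since $\partial_aS_\beta=p_a$, part (b) follows by applying (a) along the segment from $Y$ to $Y'$. For (c), take $G,G'$ independent and set $X_t=Y+\sqrt t\,G+\sqrt{1-t}\,G'$. Gaussian integration by parts gives
$$\frac{d}{dt}E\Psi(X_t)=\frac12\sum_{a,a'}(EG_aG_{a'}-EG'_aG'_{a'})\,E\,\partial_a\partial_{a'}\Psi(X_t),$$
and we conclude with \eqref{eq-deriv}.
\end{proof}

\subsection{The reversed flow}
Set
$$\delta=\sqrt c,\qquad L=2\pi/\delta,\qquad N=\lceil L\rceil .$$
We use the coordinate $z=e^{-i\delta w}$, with $w$ in the upper half plane $\HH$. By \eqref{eq-herglotz}, the map $F$ becomes $w\mapsto w+g(w)$, where
\begin{equation}\label{eq-g}
g(w)=-\delta\int\cot\frac{\delta(w-u)}2\,\nu(du)=i\delta+\gamma(w),\qquad
\gamma(w)=2i\delta\sum_{r\ge1}\hat\nu_re^{ir\delta w},
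\end{equation}
and $\hat\nu_r=\int e^{-ir\delta u}\nu(du)$. The function $g$ has period $L$, and $\Im g>0$. Moreover, $|\hat\nu_r|\le1$ and $|\hat\nu_r-1|\le\Lambda r\delta$. If $U$ is uniform on $[0,L)$, the Fourier series gives
\begin{equation}\label{eq-step}
|\gamma(w)|\le\frac2{\Im w},\qquad E\gamma(w-U)=0,\qquad E|\gamma(w-U)|^2\le\frac{2\delta}{\Im w},
\end{equation}
and
\begin{equation}\label{eq-stepcov}
E\big[\Im\gamma(w-U)\,\Im\gamma(w'-U)\big]=2\delta^2\Re\sum_{r\ge1}|\hat\nu_r|^2e^{ir\delta(w-\overline{w'})}.
\end{equation}

Let $U_1,U_2,\ldots$ be independent copies of $U$, generating the filtration $(\FF_k)$. Define $Z_0(w)=w$ and
$$Z_{k+1}(w)=Z_k(w)+g(Z_k(w)-U_{k+1}),\qquad D_k(w)=Z_k(w)-w-ik\delta .$$
Then $D_k(w)$ is a martingale and $\Im Z_k(w)$ is increasing in $k$. The map $Z_n$ represents $F_n\circ\cdots\circ F_1$, which has the same law as $\Phi_n$. This reversal is standard for HL(0), see \cite{RZ,NT}. From now on, $R_n$ and $M_n$ refer to the reversed composition.

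Fix an integer $q\ge1$ and let $I=\{0,\ldots,qN-1\}$. For $a\in I$, set
$$w_a=\frac{aL}{qN}+\frac iq,\qquad j(a)=\lfloor a/q\rfloor,\qquad x_a=\frac{j(a)L}N,$$
so that $|w_a-x_a|\le2$. Define $H_k\in\R^I$ by $H_k(a)=\Im D_k(w_a)$.

\begin{lemma}\label{lem-grid}
Almost surely, $M_n-3/q\le H_n^*\le M_n$.
\end{lemma}

\begin{proof}
Write $\Phi=F_n\circ\cdots\circ F_1$. By the maximum principle, $\sup_\Delta|\Phi(z)/z|=R_n$. Hence $h=M_n-\Im D_n$ is a nonnegative harmonic function on $\HH$, which gives the upper bound.

The image under $\Phi$ of the circle $|z|=e^{\delta/q}$ surrounds the cluster, and so contains a point of modulus at least $R_n$. Thus $h(x+i/q)\le1/q$ for some $x\in\R$. Modulo $L$, the point $x+i/q$ is within hyperbolic distance $1$ of some $w_a$. Harnack's inequality gives $h(w_a)\le e/q$.
\end{proof}

The next estimate is proved in the appendix.

\begin{lemma}\label{lem-mom}
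For every $\lambda>0$ there is $C=C(\lambda,q)$ such that
$$Ee^{\lambda|D_k(w)|}\le C(1+k\delta)^C\qquad\text{for all $k\ge0$ and $\Im w\ge1/q$.}$$
\end{lemma}

\subsection{The Gaussian field}
For $0<\eps\le T\le\infty$, let
\begin{equation}\label{eq-K}
K_{\eps,T}(\theta)=\sum_{r\ge1}\frac{e^{-2r\eps}-e^{-2rT}}r\cos r\theta
=\log\left|\frac{1-e^{-2T+i\theta}}{1-e^{-2\eps+i\theta}}\right| .
\end{equation}
Let $G(\eps,T)$ be the centered stationary Gaussian field on $\Z/N\Z$ with covariance $K_{\eps,T}(2\pi(j-j')/N)$. We also regard it as a vector in $\R^I$, through $a\mapsto j(a)$. This adds $(\log q)/\beta$ to $S_\beta$, and by stationarity $Ep_a(G(\eps,T))=1/|I|$.

Write $d_N$ for the distance on $\Z/N\Z$. If $N\eps$ is bounded above and below and $T\ge\tau$, then $G=G(\eps,T)$ satisfies, for some constant $\alpha$,
\begin{equation}\label{eq-log}
\Big|EG_jG_{j'}-\log\frac N{1+d_N(j,j')}\Big|\le\alpha\qquad\text{for all $j,j'$.}
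\end{equation}
Set
$$m(N)=\sqrt2\log N-\frac3{2\sqrt2}\log\log N .$$
As $c\to0$, the difference $m(N)-m_c$ converges to a constant.

A field that satisfies \eqref{eq-log} satisfies Assumptions (A.0) and (A.1) of \cite{DRZ} in dimension one. We may therefore quote \cite[Proposition 1.1 and Theorem 1.2]{DRZ}, which are obtained by comparison with the branching random walks of \cite{BZ}.

\begin{lemma}[Ding--Roy--Zeitouni]\label{lem-drz}
Under \eqref{eq-log}, there is $C=C(\alpha)$ such that $|EG^*-m(N)|\le C$ and, for all $z\ge1$, $y\ge0$ and $A\subset\Z/N\Z$,
\begin{gather*}
P(G^*\ge m(N)+z)\le Cze^{-\sqrt2z},\\
P\Big(\max_{j\in A}G_j\ge m(N)-y\Big)\le C\Big(\frac{|A|}N\Big)^{1/2}e^{\sqrt2y}.
\end{gather*}
\end{lemma}

We need the following consequence for smoothed maxima.

\begin{lemma}\label{lem-free}
Under \eqref{eq-log}, $E|S_\beta(G)-m(N)|\le C(\alpha)$ for all $\beta\ge6$.
\end{lemma}

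\begin{proof}
Write $m=m(N)$. Lemma \ref{lem-drz} implies $E|G^*-m|\le C$. Since $G^*\le S_\beta(G)\le S_6(G)$, it remains to bound $E(S_6(G)-m)_+$.

Let $\mathcal N(y)=|\{j:G_j\ge m-y\}|$. Form $A$ by including each site independently with probability $1/k$. On the event $\mathcal N(y)\ge k$, the set $A$ contains one of the sites counted by $\mathcal N(y)$ with probability at least $1/2$. By Lemma \ref{lem-drz} and Jensen's inequality,
$$P(\mathcal N(y)\ge k)\le Ck^{-1/2}e^{\sqrt2y},\qquad\text{and so}\qquad E\,\mathcal N(y)^{1/4}\le Ce^{\sqrt2y}.$$
Since $6/4>\sqrt2$, the sum $\Sigma=\sum_{y=0}^\infty e^{-6y}\mathcal N(y+1)$ satisfies $E\Sigma^{1/4}\le C$. The lemma now follows from
$$\sum_je^{6(G_j-m)}\le e^{6(G^*-m)_+}\,\Sigma .\qedhere$$
\end{proof}

\section{The comparison}\label{sec-comp}

In this section we replace all the steps of the flow after step $k_0$ by a Gaussian field. The error is bounded uniformly in $n$, and it is small when $k_0\delta$ is large.

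\begin{proposition}\label{prop-comp}
Fix $q$ and $\beta$. Let $k_0\le n$ satisfy $s_0:=k_0\delta\ge1$, and let $G=G(\delta s_0,cn)$ be independent of the flow. Then
$$\dd\big(S_\beta(H_n),S_\beta(H_{k_0}+G)\big)\le C\big(s_0^{-1/2}+\delta^{1/2}\big),$$
where $C$ does not depend on $k_0$.
\end{proposition}

\begin{proof}
For $k_0<k\le n$, let $\Gamma_k$ have the law of $G(c(k-1),ck)$. We take these fields independent of each other and of the flow. Set $G^{(k)}=\sum_{l=k+1}^n\Gamma_l$. By \eqref{eq-K}, $G^{(k_0)}$ has the law of $G$. For $\psi\in\TT$ and $\Psi=\psi\circ S_\beta$,
$$E\Psi(H_n)-E\Psi(H_{k_0}+G)=\sum_{k=k_0}^{n-1}\mathcal E_k,$$
where
$$\mathcal E_k=E\Psi(H_{k+1}+G^{(k+1)})-E\Psi(H_k+G^{(k)}).$$
Fix $k$, and abbreviate
\begin{gather*}
s=k\delta,\qquad X=H_k+G^{(k+1)},\qquad\xi=H_{k+1}-H_k,\qquad\Gamma=\Gamma_{k+1},\\
\rho_a=|D_k(w_a)|,\qquad e_a=\frac{\delta(1+\rho_a^2)}{s^2}.
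\end{gather*}
Then $\mathcal E_k=E\Psi(X+\xi)-E\Psi(X+\Gamma)$. Given $\FF_k$ and $G^{(k+1)}$, both $\xi$ and $\Gamma$ are centered, so the first order terms in the Taylor expansions at $X$ vanish.

We begin with the second order terms. By \eqref{eq-stepcov} and \eqref{eq-K},
\begin{align*}
E(\xi_a\xi_{a'}\mid\FF_k)&=2\delta^2\Re\sum_{r\ge1}|\hat\nu_r|^2e^{ir\delta\zeta},
&\zeta&=Z_k(w_a)-\overline{Z_k(w_{a'})},\\
E\,\Gamma_a\Gamma_{a'}&=2\delta\int_s^{s+\delta}\Re\sum_{r\ge1}e^{ir\delta\zeta_t}\,dt,
&\zeta_t&=x_a-x_{a'}+2it .
\end{align*}
Note that $|\zeta-\zeta_t|\le\rho_a+\rho_{a'}+6$ and $E\Gamma_a^2\le\delta/s$. We claim that
\begin{equation}\label{eq-coverr}
|E(\xi_a\xi_{a'}\mid\FF_k)-E\,\Gamma_a\Gamma_{a'}|\le C(e_a+e_{a'}).
\end{equation}
Suppose first that $\rho_a\vee\rho_{a'}\le s/2$. Then $\zeta$ and $\zeta_t$ both have imaginary part at least $s$, and so
$$\big||\hat\nu_r|^2e^{ir\delta\zeta}-e^{ir\delta\zeta_t}\big|\le r\delta\,\big(2\Lambda+|\zeta-\zeta_t|\big)e^{-r\delta s}.$$
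Since $\sum_rre^{-r\delta s}\le(\delta s)^{-2}$, this gives \eqref{eq-coverr}. If instead $\rho_a\vee\rho_{a'}>s/2$, then $e_a+e_{a'}\ge\delta/4$. Both covariances are at most $C\delta$ in absolute value, by \eqref{eq-step} and $\Im Z_k(w_a)\ge1/q$, so \eqref{eq-coverr} holds again. By \eqref{eq-deriv}, the second order terms contribute at most $CE\langle e\rangle_X$ to $|\mathcal E_k|$.

We turn to the remainders. By \eqref{eq-step}, $|\xi_a|\le2q$ for all $a$. Hence $p_a(X+t\xi)\le Cp_a(X)$ for $0\le t\le1$. Distinguishing again whether $\rho_a\le s/2$, we also have
$$E(|\xi_a|^3\mid\FF_k)\le\frac{4\delta}{(\Im Z_k(w_a))^2}\le Ce_a .$$
By \eqref{eq-deriv}, the remainder for $\xi$ has mean at most $CE\langle e\rangle_X$. For $\Gamma$, Lemma \ref{lem-gibbs}(a) gives $E\langle|\Gamma|^3\rangle_{X+t\Gamma}\le C(\delta/s)^{3/2}$. Altogether,
\begin{equation}\label{eq-onestep}
|\mathcal E_k|\le\frac{C\delta}{s^2}\,E\langle1+\rho^2\rangle_X+C\Big(\frac\delta s\Big)^{3/2}.
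\end{equation}

It remains to bound the displacement $\rho$ at a point chosen according to the weights $p_a(X)$. The field $G^{(k+1)}$ is independent of $(H_k,\rho)$. So Lemmas \ref{lem-gibbs}(a) and \ref{lem-mom} give
$$E\langle e^{\rho}\rangle_X\le C(1+s)^C .$$
The function $y\mapsto\log^2(e+y)$ is concave on $[0,\infty)$. By Jensen's inequality, $E\langle\rho^2\rangle_X\le C\log^2(2+s)$. We substitute this in \eqref{eq-onestep} and sum over $s=k\delta\ge s_0$ to complete the proof.
\end{proof}

\section{The expected outradius}\label{sec-tight}

We prove Theorem \ref{theo-2} by way of its analog for smoothed maxima.

\begin{proposition}\label{prop-tight}
Fix $q$, $\tau$ and $\beta\ge6$. Then $E|S_\beta(H_n)-m(N)|\le C$ whenever $cn\ge\tau$.
\end{proposition}

\begin{proof}
Take $k_0=\lceil1/\delta\rceil$ in Proposition \ref{prop-comp}. The function $\psi(x)=(1+(x-m(N))^2)^{1/2}$ belongs to $\TT$, and therefore
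$$E|S_\beta(H_n)-m(N)|\le E|S_\beta(H_{k_0}+G)-m(N)|+C .$$
By Lemmas \ref{lem-gibbs}(b) and \ref{lem-mom}, $E|S_\beta(H_{k_0}+G)-S_\beta(G)|\le C$. The field $G$ satisfies \eqref{eq-log}, so Lemma \ref{lem-free} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-2}]
Take $q=1$. By Lemma \ref{lem-grid} and \eqref{eq-soft},
$$2S_{12}(H_n)-S_6(H_n)\le M_n\le S_6(H_n)+3 .$$
By Proposition \ref{prop-tight}, both bounds are within a constant of $m(N)$ in $L^1$.
\end{proof}

\section{The limit law}\label{sec-limit}

We now work under the hypotheses of Theorem \ref{theo-1}. For an integer $\sigma\ge1$, write
$$G^{N,\sigma}=G(2\pi\sigma/N,T),$$
with the convention that $G^{N,\sigma}=0$ if $2\pi\sigma/N>T$. We identify $\Z/N\Z$ with $\{0,\ldots,N-1\}$. A random sequence $v=(v_j)_{j\in\Z}$ is called \emph{local} if it is stationary, has finite range of dependence, and is bounded by a constant. It is always taken independent of the Gaussian fields. Theorem \ref{theo-1} follows from the next two propositions.

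\begin{proposition}\label{prop-approx}
For every $\eps>0$, there exist $\sigma$ and a local sequence $v$ such that
$$\limsup_{c\to0}\dd\big(M_n,(v+G^{N,\sigma})^*\big)\le\eps .$$
\end{proposition}

\begin{proposition}\label{prop-gauss}
There is a positive and finite random variable $\ZZ_T$ with the following property. For every $\sigma$ and every local sequence $v$, there is $b\in(0,\infty)$ such that, for all $x\in\R$,
$$\lim_{N\to\infty}P\big((v+G^{N,\sigma})^*-m(N)\le x\big)=E\exp\big(-b\,\ZZ_Te^{-\sqrt2x}\big).$$
\end{proposition}

Proposition \ref{prop-gauss} is proved in Section \ref{sec-gauss}.

\begin{proof}[Proof of Theorem \ref{theo-1} (assuming Propositions \ref{prop-approx} and \ref{prop-gauss})]
Denote by $\mu_b$ the limit law in Proposition \ref{prop-gauss}. These laws are translates of each other. By Theorem \ref{theo-2}, $M_n-m(N)$ is tight. Let $\mu$ be any subsequential limit law.

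The two propositions provide constants $b_\eps$, which do not depend on the subsequence, such that $|\int\psi\,d\mu-\int\psi\,d\mu_{b_\eps}|\le\eps$ for all bounded $\psi\in\TT$. Hence $\mu_{b_\eps}\to\mu$ weakly as $\eps\to0$. It follows that $b_\eps$ converges to some $b\in(0,\infty)$, and that $\mu=\mu_b$ for every subsequence.

Two sequences with the same $\nu_0$ and $T$ can be interleaved, so $b$ depends only on $\nu_0$ and $T$. Replacing $m(N)$ by $m_c$ changes only the value of $b$.
\end{proof}

To prove Proposition \ref{prop-approx}, we use the fact that the first $O(1/\delta)$ steps of the flow act almost locally. The proof is in the appendix.

\begin{lemma}\label{lem-local}
Fix $q$ and $\sigma$, and let $k_0=\lceil\sigma/\delta\rceil$. There are random sequences $(V^R_a)_{a\in\Z}$, $R\ge1$, whose laws do not depend on $c$, with the following properties. Each has finite range of dependence and is invariant in law under the shift by $q$. Moreover, they can be coupled with the flow so that
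$$\lim_{R\to\infty}\limsup_{c\to0}\frac1{|I|}\sum_{a\in I}E\big(|H_{k_0}(a)-V_a^R|\wedge1\big)=0 .$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop-approx}]
Let $\eps<1$. We choose the parameters one after another.

First choose $q\ge3/\eps$. By Lemma \ref{lem-grid}, $|M_n-H_n^*|\le\eps$. By Proposition \ref{prop-tight}, there is a constant $C_1$ such that
\begin{equation}\label{eq-spread}
E\big(S_6(H_n)-S_{12}(H_n)\big)\le C_1 .
\end{equation}
Next choose $\beta_1\ge12$ with $12(C_1+6)/\beta_1\le\eps$. In the following two steps, $\beta$ runs over the three values $6,12,\beta_1$.

Let $k_0=\lceil\sigma/\delta\rceil$. From \eqref{eq-K}, $|K_{\eps_1,\eps_2}(\theta)|\le K_{\eps_1,\eps_2}(0)$. It follows that, for fixed $\sigma$, the covariances of $G(ck_0,cn)$ and $G^{N,\sigma}$ differ by $o(1)$, uniformly. By Proposition \ref{prop-comp} and Lemma \ref{lem-gibbs}(c), we can choose $\sigma$ so large that
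\begin{equation}\label{eq-a1}
\limsup_{c\to0}\dd\big(S_\beta(H_n),S_\beta(H_{k_0}+G^{N,\sigma})\big)\le\eps .
\end{equation}

Let $[x]_B$ denote the vector $x$ with its coordinates truncated to $[-B,B]$. By Lemmas \ref{lem-gibbs}(b) and \ref{lem-mom}, we can choose $B$, independent of $c$, so that
\begin{equation}\label{eq-a2}
E\big|S_\beta(H_{k_0}+G^{N,\sigma})-S_\beta([H_{k_0}]_B+G^{N,\sigma})\big|\le\eps .
\end{equation}
With $B$ fixed, Lemmas \ref{lem-gibbs}(b) and \ref{lem-local} allow us to choose $R$ so that the vector $X=[V^R]_B+G^{N,\sigma}\in\R^I$ satisfies
\begin{equation}\label{eq-a3}
\limsup_{c\to0}E\big|S_\beta([H_{k_0}]_B+G^{N,\sigma})-S_\beta(X)\big|\le\eps .
\end{equation}

By \eqref{eq-a1}--\eqref{eq-a3}, $\limsup\dd(S_\beta(H_n),S_\beta(X))\le3\eps$ for the three values of $\beta$. The identity function belongs to $\TT$, so \eqref{eq-spread} gives
$$\limsup_{c\to0}E\big(S_6(X)-S_{12}(X)\big)\le C_1+6 .$$
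Applying \eqref{eq-soft} with $\beta=\beta_1$ to both $H_n$ and $X$, we conclude that $\limsup\dd(M_n,X^*)\le6\eps$. Finally, $X^*=(v+G^{N,\sigma})^*$, where $v_j=\max_{\lfloor a/q\rfloor=j}[V^R_a]_B$ is a local sequence. Since $\eps$ was arbitrary, this proves the proposition.
\end{proof}

\section{Proof of Proposition \ref{prop-gauss}}\label{sec-gauss}

Near the maximum, adding $v_j$ to the field has the same effect as multiplying it by $1+v_j/(\sqrt2\log N)$. For constant shifts, this observation is familiar from \cite{BL,DRZ}. Given $v$, the rescaled field is centered and Gaussian, with a covariance that is inhomogeneous on small scales. Such fields are covered by \cite[Theorem 1.4]{SZ}. We state the special case in which the dimension is one and the error functions $\mathsf T,\mathsf R^{(1)},\mathsf R^{(2)}$ of \cite[Assumption 1.3]{SZ} are constant. For $\varphi\in\R^N$, set
$$\ZZ(\varphi)=\sum_j(\sqrt2\log N-\varphi_j)\,e^{-\sqrt2(\sqrt2\log N-\varphi_j)} .$$

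\begin{lemma}[Schweiger--Zeitouni]\label{lem-sz}
For $N\ge1$ and $w\in\Z$, let $\varphi^{N,w}$ be a centered Gaussian field on $\{w,\ldots,w+N-1\}$, with covariance $Q=Q^{N,w}$. Call a site $\eta$-interior if its distance to the complement of this interval is at least $\eta N$. Assume the following.

{\rm(i)} There are constants $\alpha$ and $\alpha_\eta$, $\eta>0$, such that
$$Q(j,j)\le\log N+\alpha,\qquad Q(j,j)-Q(j,j')\le\log_+|j-j'|+\alpha$$
for all $j,j'$, and $|Q(j,j')-\log N+\log_+|j-j'||\le\alpha_\eta$ for $\eta$-interior $j,j'$.

{\rm(ii)} There are a function $\kappa$ on $\Z^2$ and a function $h$, continuous off the diagonal of $(0,1)^2$, such that for each $\eta>0$, as $N\to\infty$,
\begin{align*}
Q(j,j')-\log N-\kappa(j,j')&\to0\quad\text{for }|j-j'|\le1/\eta,\\
Q(j,j')-h\big(\tfrac{j-w}N,\tfrac{j'-w}N\big)&\to0\quad\text{for }|j-j'|\ge\eta N,
\end{align*}
uniformly in $w$ and in $\eta$-interior $j,j'$.

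{\rm(iii)} Given $J,J'\ge1$, split $\{0,\ldots,N-1\}$ into $J$ consecutive intervals of length $\lfloor N/J\rfloor$, and each interval into consecutive blocks of length $J'$, discarding remainders. For each interval, consider the empirical distribution of the laws of $\varphi^{J',w}_{w+\cdot}$, where $w$ runs over the left endpoints of its blocks. As $N\to\infty$, it converges weakly to a limit that depends only on $J'$.

Then $\ZZ(\varphi^{N,0})$ converges in law to some $\ZZ$, and there is $b>0$ such that
$$P\big((\varphi^{N,0})^*-m(N)\le x\big)\to E\exp\big(-b\,\ZZ e^{-\sqrt2x}\big),\qquad x\in\R .$$
\end{lemma}

Write $G=G^{N,\sigma}$ and $\ell=\log N$. Given $v$, define
$$\varphi^{N,w}_j=\Big(1+\frac{v_j}{\sqrt2\log(N+1)}\Big)G_{j-w},\qquad\varphi=\varphi^{N,0}.$$
By Lemma \ref{lem-drz}, $G^*=m(N)+O(1)$ in probability, and by symmetry $\max_j|G_j|\le2\ell$ with probability tending to one. On this event $|\varphi_j-G_j|\le C$ for all $j$. The maxima of $\varphi$ and $v+G$ are then attained at sites with $G_j\ge G^*-C$, where $G_j/(\sqrt2\ell)$ is close to $1$. Hence
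\begin{equation}\label{eq-rescale}
\varphi^*-(v+G)^*\to0\quad\text{in probability.}
\end{equation}

We now check the assumptions of Lemma \ref{lem-sz}. With $K=K_{2\pi\sigma/N,T}(2\pi(j-j')/N)$, we have $|K|\le\ell+C$ and
$$Q(j,j')=K+\frac{(v_j+v_{j'})K}{\sqrt2\,\ell}+O(1/\ell).$$
Assumption (i) therefore follows from \eqref{eq-log}. By \eqref{eq-K}, assumption (ii) holds with
\begin{align*}
\kappa(j,j')&=\log\frac{1-e^{-2T}}{2\pi|2\sigma+i(j-j')|}+\frac{v_j+v_{j'}}{\sqrt2},\\
h(x,y)&=\log\left|\frac{1-e^{-2T+2\pi i(x-y)}}{1-e^{2\pi i(x-y)}}\right| .
\end{align*}
The law of $\varphi^{J',w}_{w+\cdot}$ is a fixed continuous function of $(v_w,\ldots,v_{w+J'-1})$. So (iii) holds for almost every $v$, by the ergodic theorem applied in each residue class modulo $J'$.

Thus, for almost every $v$, the conclusion of Lemma \ref{lem-sz} holds with some $\ZZ^v$ and $b(v)$. The limit law of $\varphi^*-m(N)$ does not change if finitely many $v_j$ are modified, because $G_j$ is of order $\sqrt\ell$ for fixed $j$. The tail $\sigma$-field of $v$ is trivial, so this limit law is deterministic.

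Taking $v=0$, we see that $\ZZ(G^{N,\sigma})$ converges in law to some $\ZZ_{T,\sigma}$. This variable is positive and finite, since $G^*-m(N)$ is tight. We define $\ZZ_T=\ZZ_{T,1}$. In view of \eqref{eq-rescale}, it remains to show that $\ZZ^v$ and $\ZZ_{T,\sigma}$ are equal in law to deterministic positive multiples of $\ZZ_T$.

Set $u_j=\sqrt2\ell-G_j$ and $\omega_j=u_je^{-\sqrt2u_j}$, so that $\ZZ(G)=\sum_j\omega_j$. Since $3/(2\sqrt2)>1$, we have $\min_ju_j\ge\log\ell$ with probability tending to one. On this event, the $\omega_j$ are positive and $\max_j\omega_j=o(1)$. Suppose that $(A_j)$ is independent of $G$, has constant mean $\bar A$, and satisfies $\sum_{j'}|\Cov(A_j,A_{j'})|\le C$ for all $j$. Given $G$, the variance of $\sum_j\omega_jA_j$ is at most $C\sum_j\omega_j^2$. As $\ZZ(G)$ is tight, we obtain
\begin{equation}\label{eq-average}
\sum_j\omega_jA_j-\bar A\,\ZZ(G)\to0\quad\text{in probability.}
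\end{equation}

Consider first $\ZZ^v$. We have $\sqrt2\ell-\varphi_j=u_j-v_j+O((1+|u_j|)/\ell)$. If $\log\ell\le u_j\le\ell^{3/4}$, the $j$-th term of $\ZZ(\varphi)$ is therefore $(1+o(1))\,\omega_je^{\sqrt2v_j}$, uniformly in $j$. The sites with $u_j>\ell^{3/4}$ contribute to $\ZZ(\varphi)$ and to $\sum_j\omega_je^{\sqrt2v_j}$ an amount with mean at most
$$CN\,E\big[u_0e^{-\sqrt2u_0+Cu_0/\ell};\,u_0>\ell^{3/4}\big]\le C\,E\big[\tilde ue^{C\tilde u/\ell};\,\tilde u>\ell^{3/4}\big]\to0 .$$
Here we tilted the law of $G_0$ by $e^{\sqrt2G_0}$, and $\tilde u$ is Gaussian with mean $O(1)$ and variance $\ell+O(1)$. By \eqref{eq-average} with $A_j=e^{\sqrt2v_j}$, the difference $\ZZ(\varphi)-\bar A\,\ZZ(G)$ tends to $0$ in probability. Along a subsequence, this holds conditionally on almost every $v$. Hence $\ZZ^v$ has the law of $\bar A\,\ZZ_{T,\sigma}$.

Finally, write $G^{N,1}=G+W$, where $W=G(2\pi/N,2\pi\sigma/N)$ is independent of $G$. Using $|1-e^{-2\eps+i\theta}|^2=4e^{-2\eps}(\sinh^2\eps+\sin^2(\theta/2))$ in \eqref{eq-K}, we find
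$$|EW_jW_{j'}|\le\frac CN+\frac C{1+d_N(j,j')^2},\qquad EW_j^2\to\log\sigma .$$
So \eqref{eq-average} applies to $A_j=e^{\sqrt2W_j}$, with $\bar A\to\sigma$. Moreover,
$$\ZZ(G^{N,1})=\sum_j\omega_je^{\sqrt2W_j}-\sum_j\frac{\omega_j}{u_j}W_je^{\sqrt2W_j}.$$
When $\min_ju_j\ge\log\ell$, the conditional $L^1$ norm of the last sum given $G$ is at most $C\ZZ(G)/\log\ell$. Thus $\ZZ_T$ has the law of $\sigma\ZZ_{T,\sigma}$, which completes the proof of Proposition \ref{prop-gauss}.\qed

\appendix
\section{Estimates for one trajectory}

\subsection*{Proof of Lemma \ref{lem-mom}}
Write $Y_k=\Im Z_k(w)\ge1/q$ and $s=k\delta$. Let $X_k$ be one of the four martingales $\pm\Re D_k(w)$, $\pm\Im D_k(w)$. It suffices to bound $f_k=Ee^{\lambda X_k}$ for every $\lambda>0$. By \eqref{eq-step}, the increments of $X$ are bounded by $2q$, and
\begin{equation}\label{eq-exp}
E\big(e^{\lambda(X_{k+1}-X_k)}\mid\FF_k\big)\le1+C\delta/Y_k .
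\end{equation}
The same inequality with $2\lambda$ gives the crude bound $Ee^{2\lambda X_k}\le e^{C_2s}$, where $C_2=C_2(\lambda,q)$.

We next show that $Y_k$ is very unlikely to be small. Set $A=12C_2+24$ and assume that $\delta\le1/A$. Let $y'=Y_k\vee A$ and $\chi=\Im g(\Re Z_k(w)+iy'-U_{k+1})$. Given $\FF_k$, the variable $\chi$ has mean $\delta$ and takes values in $[0,3/A]$. By Harnack's inequality for the positive harmonic function $\Im g$,
$$Y_{k+1}-Y_k\ge\frac{Y_k}{y'}\,\chi\ge\frac\chi{qA}.$$
Take $\theta=qA^2/3$. Since $e^{-x}\le1-x/2$ on $[0,1]$,
$$E\big(e^{-\theta(Y_{k+1}-Y_k)}\mid\FF_k\big)\le E\big(e^{-A\chi/3}\mid\FF_k\big)\le1-A\delta/6 .$$
By Markov's inequality, $P(Y_k\le s/(4qA))\le e^{-As/12}$.

Outside this event, $1/Y_k\le C/(1+s)$. On it, we use $1/Y_k\le q$, the Cauchy--Schwarz inequality and the crude bound. Then \eqref{eq-exp} yields
$$f_{k+1}\le\Big(1+\frac{C\delta}{1+s}\Big)f_k+C\delta e^{-s}.$$
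Iterating, we get $f_k\le C(1+s)^C$.\qed

\subsection*{Proof of Lemma \ref{lem-local}}
Let $g_0(w)=-2\int(w-u)^{-1}\nu_0(du)$. By \eqref{eq-g}, $g\to g_0$ locally uniformly on $\HH$ as $c\to0$. Let $\Pi$ be a Poisson process on $\R\times[0,\sigma]$ with intensity $1/(2\pi)$. For $a\in\Z$, take the finitely many points $(u,t)\in\Pi$ with $|u-\lfloor a/q\rfloor|\le R$. Starting from $(a+i)/q$, apply the maps $w\mapsto w+g_0(w-u)$ in order of increasing $t$. Define $V_a^R$ to be the imaginary part of the result, minus $\sigma+1/q$. This sequence has the required invariance and finite range of dependence.

For the coupling, let $k_1$ be the number of points of $\Pi$ in $[0,N)\times[0,\sigma]$. Let $U_1,\ldots,U_{k_1}$ be their first coordinates multiplied by $L/N$, in order of increasing $t$, and extend the sequence by independent uniform variables. Then $(U_k)$ is i.i.d.\ and independent of $k_1$. Since $E|k_1-k_0|\le C\sqrt N$, \eqref{eq-step} gives
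\begin{equation}\label{eq-depoisson}
E|H_{k_1}(a)-H_{k_0}(a)|^2\le C\delta\sqrt N\to0 .
\end{equation}

Fix $a$ with $R<j(a)<N-R$. This excludes a vanishing fraction of $I$. Translate so that $x_a=0$, and represent the $U_k$ in $[-L/2,L/2)$. Write $Z_k=Z_k(w_a)$ and $R'=RL/N$. Define $Z'_0=w_a$ and
$$Z'_{k+1}=Z'_k+g(Z'_k-U_{k+1})\,{\bf 1}_{|U_{k+1}|\le R'}.$$
The point $Z'_{k_1}$ is built from the same points of $\Pi$ as $V_a^R$. As $c\to0$, we have $g\to g_0$, $L/N\to1$, and $k_1\delta\to\sigma$ in probability. Hence, for fixed $R$,
\begin{equation}\label{eq-finite}
\Im Z'_{k_1}-1/q-k_1\delta-V_a^R\to0\quad\text{in probability.}
\end{equation}
The convergence is uniform in $a$, because the law of the local configuration does not depend on $j(a)$.

It remains to compare $Z$ and $Z'$. The increment of $\Xi_k=Z_k-Z'_k$ is
$$\big[g(Z_k-U_{k+1})-g(Z'_k-U_{k+1})\big]+g(Z'_k-U_{k+1})\,{\bf 1}_{|U_{k+1}|>R'}.$$
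Given $\FF_k$, the first term has mean zero. Both $Z_k$ and $Z'_k$ have imaginary part at least $1/q$, so by \eqref{eq-g} its second moment is at most
$$4\delta^2\sum_{r\ge1}(r\delta)^2e^{-2r\delta/q}\,|\Xi_k|^2\le C\delta|\Xi_k|^2 .$$
For the second term, suppose that $|Z'_k|\le\sqrt R$, with $R$ large and $L\ge4R$. If $|z|\le\sqrt R+\Lambda$ and $R'<|u|\le L/2$, then
$$\delta\Big|\cot\frac{\delta u}2\Big|\le\frac C{|u|},\qquad
\delta\Big|\cot\frac{\delta(z-u)}2+\cot\frac{\delta u}2\Big|\le\frac{C\sqrt R}{u^2}.$$
Since the cotangent is odd, the second term has conditional mean at most $C\delta/\sqrt R$ in modulus. Its conditional second moment is at most $C\delta/R$.

Let $\varrho$ be the first $k$ with $|Z'_k|>\sqrt R$. The preceding bounds give
$$E|\Xi_{(k+1)\wedge\varrho}|^2\le(1+C\delta)E|\Xi_{k\wedge\varrho}|^2+C\delta/R ,$$
and so $E|\Xi_{k\wedge\varrho}|^2\le C/R$ for $k\le2k_0$. By \eqref{eq-step} and Doob's inequality, $E\max_{k\le2k_0}|Z_k|^2\le C$. On the event $\varrho\le2k_0$, either $|\Xi_\varrho|>1$ or $|Z_\varrho|>\sqrt R-1$. Therefore $P(\varrho\le2k_0)\le C/R$. Since $k_1$ is independent of $(U_k)$ and $P(k_1>2k_0)\to0$, we conclude that
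$$\limsup_{c\to0}E\big(|\Xi_{k_1}|\wedge1\big)\le C/\sqrt R ,$$
uniformly in $a$. Together with \eqref{eq-depoisson} and \eqref{eq-finite}, this proves the lemma.\qed

\end{document}
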